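\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,tikz-cd,geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Rel}{\mathrm{Rel}}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\sP}{s\mathcal{P}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\wFun}{w\mathrm{Fun}}
\newcommand{\Diag}{\mathrm{Diag}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Ex}{\mathrm{Ex}}
\newcommand{\Sd}{\mathrm{Sd}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
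\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{notation}[equation]{Notation}

\title[Relative strict $n$-categories]{Strict $n$-Categories with Weak Equivalences Model $(\infty,n)$-Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A \emph{relative $n$-category} is a strict $n$-category with a chosen subcategory of $1$-morphisms. For every $1\le n\le\omega$ we give relative $n$-categories a model structure that is Quillen equivalent to $\Theta_n$-spaces. Its weak equivalences are the functors that become equivalences of $(\infty,n)$-categories once the chosen morphisms are inverted. This extends the theorem of Barwick and Kan from dimension one to all dimensions. In particular, every $(\infty,n)$-category is the localization of a gaunt $n$-category at a set of $1$-morphisms.

The proof compares a strict \emph{Grothendieck construction} with a level-wise homotopy colimit and, following Rasekh, localizes afterwards. For finite $n$ we also show that one can invert $2$-morphisms instead of $1$-morphisms, but not $3$-morphisms.
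\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{$(\infty,1)$-Categories and Their Presentations}
Many $(\infty,1)$-categories arise from an ordinary category by inverting a class of weak equivalences. Barwick and Kan proved that nothing is lost by working with such data. The category of \emph{relative categories} has a model structure Quillen equivalent to complete Segal spaces \cite{BK12a,Rez01}, and its weak equivalences are the functors that induce equivalences of localizations \cite{BK12b}. So all higher coherences of an $(\infty,1)$-category can be recovered from a strict structure and a set of morphisms.

This theorem has been revisited from several sides. An explicit presentation of a quasi-category as a localization is due to Joyal \cite{Ste17,Cis19}. Mazel-Gee showed that Rezk's \emph{classification diagram} always computes the localization \cite{MG19}, and Arakawa and Cnossen gave a short proof \cite{AC25}. There are also versions for monoidal $\infty$-categories \cite{Ara25} and for $\infty$-operads \cite{ACP25}.

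\subsection{The Problem in Higher Dimensions}
The corresponding problem for $(\infty,n)$-categories is the following.
\begin{quote}
Do strict $n$-categories with weak equivalences model $(\infty,n)$-categories, and is there a model structure that expresses this?
\end{quote}
Strict $n$-categories alone are too rigid: by the Eckmann--Hilton argument, no strict $3$-groupoid models the $3$-type of $S^2$ \cite{Sim98}. The question is whether localization removes this obstruction and all the higher ones.

The known results concern targets of low categorical dimension. Thomason showed that categories model spaces \cite{Tho80}. Ara, Maltsiniotis and Chiche extended this to $2$-categories \cite{AM14,Chi15}, and Gagna proved that strict $n$-categories model homotopy types for all $n$ \cite{Gag18}. The Thomason model structure conjectured in \cite{AM14} was recently constructed in every dimension \cite{Ope26}. One level up, Pavlov showed that strict $2$-categories model $(\infty,1)$-categories \cite{Pav24}. Barwick and Kan did find a model for higher categories, the \emph{$n$-relative categories} \cite{BK13}, but these are ordinary categories with $n+1$ distinguished subcategories and not strict $n$-categories. To our knowledge the problem above has remained open for $n\ge2$.

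\subsection{Working Level-Wise}
We work level-wise and then localize, as in Rasekh's theory of fibrations of $(\infty,n)$-categories \cite{Ras21}. There a functor valued in $(\infty,n)$-categories is first regarded as a functor valued in simplicial presheaves on a category $\cD$. It is encoded by a \emph{$\cD$-left fibration}, which is an ordinary left fibration at each object of $\cD$. The Segal and completeness conditions are imposed only at the end, by localization.

The total object of a $\cD$-left fibration is a kind of double category, so it does not look like a source of strict $n$-categories. Our main observation is that it is one. Take a diagram of strict $n$-categories, form its Grothendieck construction as a strict $n$-category, and mark the coCartesian morphisms. The classification diagram of the result is \emph{level-wise} equivalent to the diagonal of the associated $\Theta_n$-left fibration (Theorem~\ref{the:comparison}). Applied to the diagram of cells of a presheaf, this shows that relative $n$-categories model \emph{all} simplicial presheaves on $\Theta_n$, with no Segal condition in sight. We then localize.

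That a localized Grothendieck construction computes a colimit is a familiar principle \cite{Tho79,Lur09,Lou24}. The level-wise form is what produces a natural inverse to the classification diagram.

\subsection{Returning to $(\infty,n)$-Categories}
Write $\Rel_n$ for the category of strict $n$-categories $C$ equipped with a subcategory $W$ of $1$-morphisms.

\begin{theorem*}
Let $1\le n\le\omega$. There is a left proper combinatorial model structure on $\Rel_n$ with the following properties (Theorem~\ref{the:main}).
\begin{itemize}
\item \textbf{Weak Equivalences:} A functor $(C,W)\to(C',W')$ is a weak equivalence if and only if $C[W^{-1}]\to C'[W'^{-1}]$ is an equivalence of $(\infty,n)$-categories.
\item \textbf{Comparison:} It is Quillen equivalent to the model structure for $(\infty,n)$-categories on $\Theta_n$-spaces, and the induced equivalence of $\infty$-categories is $(C,W)\mapsto C[W^{-1}]$.
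\item \textbf{Strictification:} Every $(\infty,n)$-category is of the form $C[W^{-1}]$ for an explicit gaunt $n$-category $C$.
\item \textbf{Colimits:} Homotopy colimits are given by the strict Grothendieck construction.
\end{itemize}
Moreover, we have the following variants.
\begin{itemize}
\item \textbf{No Marking:} Strict $n$-categories carry a model structure that models the $(\infty,n)$-categories whose $1$-morphisms are invertible (Corollary~\ref{cor:unmarked}).
\item \textbf{Monoidal Structures:} For finite $n$, strict monoidal relative $n$-categories model monoidal $(\infty,n)$-categories (Corollary~\ref{cor:monoidal}).
\item \textbf{Higher Markings:} For finite $n$, strict $n$-categories with marked $2$-morphisms also model $(\infty,n)$-categories (Corollary~\ref{cor:monoidal}). With marked $3$-morphisms this is false (Example~\ref{ex:three}).
\end{itemize}
\end{theorem*}

\subsection{Outline}
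Section~\ref{sec:review} reviews $\Theta$-spaces and introduces the classification diagram. Section~\ref{sec:groth} compares the two Grothendieck constructions and inverts the classification diagram. Section~\ref{sec:level} constructs a level-wise model structure, which Section~\ref{sec:local} localizes. Section~\ref{sec:infn} specializes to $(\infty,n)$-categories, and Section~\ref{sec:next} lists some open questions.

\subsection{Background}
We use standard facts about model categories \cite{Hir03} and $\infty$-categories \cite{Lur09}. From \cite{Ras21} we take the plan of localizing last and the construction recalled in Subsection~\ref{subsec:left}. Our use of Dwyer maps and double subdivision follows \cite{Tho80,BK12a}. The proof of Theorem~\ref{the:localization} is close in spirit to the one for $n=1$ in \cite{AC25}.

\subsection{Notation}
We fix $1\le n\le\omega$, with $\omega-1=\omega$. We write $n\Cat$ for the category of small strict $n$-categories, that is, categories enriched in $(n-1)\Cat$. Functors and natural transformations between them are always strict. Ordinary categories are $n$-categories with discrete hom objects, and $N$ is their usual nerve. An $n$-category is \emph{gaunt} if its only invertible cells are identities.

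\section{A Review of $\Theta$-Spaces and Relative $n$-Categories}\label{sec:review}

\subsection{$\Theta$-Spaces}
Let $\Theta=\Theta_n\subset n\Cat$ be Joyal's cell category. Its objects are the $n$-categories $\theta=[k](c_1,\dots,c_k)$ with $c_i\in\Theta_{n-1}$. The objects of $\theta$ are $0,\dots,k$, and
\[
\theta(l,m)=c_{l+1}\times\dots\times c_m\quad(l\le m),\qquad \theta(l,m)=\emptyset\quad(l>m).
\]
For $l\le m$ the hom object $\theta(l,m)$ is nonempty and connected. In particular, a functor from $\theta$ to an ordinary category factors uniquely through $\theta\to[k]$.

We write $\sP(\Theta)$ for the category of simplicial presheaves on $\Theta$, called \emph{$\Theta$-spaces}, and $F[\theta]$ for the representables. The \emph{cellular nerve} $N_\Theta C=\Hom(-,C)$ is a discrete $\Theta$-space. The functor $N_\Theta$ is fully faithful \cite{Ber02}, so every $n$-category is the canonical colimit of its cells.

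For a set $S$ of maps of $\Theta$-spaces we have the usual notions of $S$-local object and $S$-equivalence, and a localization functor $L_S$ on the underlying $\infty$-category.

\begin{definition}
The set $S$ is \emph{admissible} if every $S$-local object $E$ satisfies the following.
\begin{enumerate}
\item \textbf{Segal:} $E[[k](c_1,\dots,c_k)]$ is the homotopy fiber product of the spaces $E[[1](c_i)]$ over $E[0]$.
\item \textbf{Completeness:} The degeneracy $E[0]\to E[1]$ is an equivalence onto the union of the components that consist of equivalences.
\end{enumerate}
\end{definition}

\begin{notation}
For finite $n$, let $S_n$ be Rezk's set of Segal and completeness maps in all dimensions \cite{Rez10}. Let $S_\omega$ be the union of these sets. The $S_n$-local objects are the \emph{$(\infty,n)$-categories}, and they form the $\infty$-category $\Cat_{(\infty,n)}$. Every set containing $S_n$ is admissible. A strict $n$-category $C$ is regarded as the $(\infty,n)$-category $L_{S_n}N_\Theta C$.
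\end{notation}

\subsection{A Reminder on $\Theta$-Left Fibrations}\label{subsec:left}
Let $I$ be a small ordinary category and $P\colon I\to\sP(\Theta)$ a functor. The Grothendieck construction of \cite[Subsection 4.2]{Ras21} is the $\Theta$-simplicial space
\[
\Big(\int_\Theta P\Big)[\theta,k]=\coprod_{i_0\to\dots\to i_k}P(i_0)[\theta]
\]
over $NI$. At each $\theta$ it is a left fibration up to Reedy fibrant replacement. We need its diagonal, which is the $\Theta$-space
\[
\Big(\Diag\int_\Theta P\Big)[\theta]_k=\Big(\int_\Theta P\Big)[\theta,k]_k .
\]
At each $\theta$ this is the Bousfield--Kan homotopy colimit of $P(-)[\theta]$. Hence $\Diag\int_\Theta P$ is the homotopy colimit of $P$, and it preserves level-wise equivalences in $P$.

We also use Thomason's theorem \cite[Theorem 1.2]{Tho79}. Let $\Phi\colon I\to\Cat$ have Grothendieck construction $\Gr(\Phi)$. Consider the map from the Bousfield--Kan homotopy colimit of $N\Phi$ to $N\Gr(\Phi)$ given by
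\begin{equation}\label{eq:thomason}
(i_0\to\dots\to i_k,\ x_0\to\dots\to x_k)\longmapsto\big((i_0,x_0)\to(i_1,a_{01*}x_1)\to\dots\to(i_k,a_{0k*}x_k)\big),
\end{equation}
where $x_l\in\Phi(i_0)$ and $a_{lm}\colon i_l\to i_m$ are the given morphisms. The theorem states that this map is a weak equivalence.

\subsection{Relative $n$-Categories}

\begin{definition}
A \emph{relative $n$-category} is a strict $n$-category $C$ with a set $W$ of $1$-morphisms that contains the identities and is closed under composition. We call the elements of $W$ \emph{marked}. A \emph{relative functor} preserves marked morphisms, and $\Rel_n$ is the resulting category. A natural transformation is \emph{marked} if its components are.
\end{definition}

The category $\Rel_n$ is locally presentable, and its filtered colimits are computed on cells and marked morphisms. The forgetful functor to $n\Cat$ has a left adjoint $C\mapsto C^\flat$, marking only identities, and a right adjoint $C\mapsto C^\sharp$, marking all $1$-morphisms. On ordinary categories $J\mapsto J^\sharp$ is left adjoint to $(C,W)\mapsto W$.

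The category $\Rel_n$ is Cartesian closed. The exponential $C^B$ is the full subcategory of the exponential in $n\Cat$ on the relative functors, marked by the marked transformations. A marked transformation between relative functors $B\to C$ is thus a map $B\times[1]^\sharp\to C$.

\begin{definition}
Let $\wFun(\theta,C)$ be the ordinary category of functors $\theta\to C$ and marked transformations. The \emph{classification diagram} of $C$ is the $\Theta$-space $RC$ with $RC[\theta]=N\wFun(\theta,C)$. Equivalently,
\[
RC[\theta]_q=\Hom_{\Rel_n}(\theta^\flat\times[q]^\sharp,C).
\]
A relative functor $f$ is a \emph{level-wise equivalence} if $Rf$ is one, and an \emph{$S$-equivalence} if $Rf$ is one.
\end{definition}

For $n=1$ this is the classification diagram of \cite{Rez01}. The $0$-simplices give a natural map $N_\Theta C\to RC$, which is an isomorphism if only identities are marked.

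\begin{lemma}\label{lem:basic}
The classification diagram has the following properties.
\begin{enumerate}
\item $R$ preserves limits and filtered colimits.
\item If there is a marked transformation from $f$ to $g$, then $Rf$ and $Rg$ are homotopic at each $\theta$.
\item Let $A$ be an $n$-category and $B$ an ordinary category, and regard $NB$ as a constant $\Theta$-space. The map
\[
\kappa\colon N_\Theta A\times NB\to R(A^\flat\times B^\sharp),\qquad (a,b)\mapsto a\times b,
\]
is a level-wise equivalence.
\item The map $\kappa$ induces a bijection $\Hom(A^\flat\times B^\sharp,C)\cong\Hom(N_\Theta A\times NB,RC)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The functors $C\mapsto RC[\theta]_q$ are corepresentable. Since $\theta$ is a finite globular sum, they are finite limits of sets of cells and marked morphisms.

(2) A marked transformation induces a natural transformation from $\wFun(\theta,f)$ to $\wFun(\theta,g)$.

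(3) For $\theta=[k](c_1,\dots,c_k)$ we have $\wFun(\theta,A^\flat\times B^\sharp)=\Hom(\theta,A)\times\Fun([k],B)$. The map $\kappa$ comes from the inclusion of constant functors $B\to\Fun([k],B)$, which has an adjoint.

(4) For $A=\theta$ and $B=[q]$ this is the Yoneda lemma. In general, write $A$ and $B$ as the canonical colimits of their cells and simplices. Both $A^\flat\times B^\sharp$ and $N_\Theta A\times NB$ preserve these colimits.
\end{proof}

\section{Grothendieck Construction for Relative $n$-Categories}\label{sec:groth}
In this section we invert $R$ up to level-wise equivalence. We first compare two Grothendieck constructions, and then apply the comparison to the cells of a $\Theta$-space.

\subsection{Comparing Two Grothendieck Constructions}

\begin{definition}
Let $G\colon I\to\Rel_n$ be a functor from a small ordinary category. The relative $n$-category $\Gr(G)$ has objects $(i,x)$ with $x\in G(i)$, and hom objects
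\[
\Gr(G)\big((i,x),(j,y)\big)=\coprod_{a\colon i\to j}G(j)(a_*x,y).
\]
Composition is $(b,g)\circ(a,f)=(ba,\,g\circ b_*f)$. A $1$-morphism $(a,f)$ is marked if $f$ is marked.
\end{definition}

\begin{theorem}\label{the:comparison}
There is a level-wise equivalence of $\Theta$-spaces
\[
\Diag\int_\Theta RG\longrightarrow R\,\Gr(G),
\]
natural in $I$ and $G$.
\end{theorem}

\begin{proof}
Fix $\theta=[k](c_1,\dots,c_k)$. Let $E_\theta$ be the ordinary Grothendieck construction of the functor $i\mapsto\wFun(\theta,G(i))$. A functor $\psi\colon\theta\to G(j)$ is also a functor into the fiber of $\Gr(G)$ over $j$. This gives a functor
\[
\iota\colon E_\theta\to\wFun(\theta,\Gr(G)),
\]
natural in $\theta$. The map of the theorem is \eqref{eq:thomason} followed by $N\iota$. It therefore suffices to show that $\iota$ has a left adjoint.

Let $\varphi\colon\theta\to\Gr(G)$ be a functor and write $\varphi(l)=(i_l,x_l)$. Its projection to $I$ factors through $[k]$ and so gives morphisms $a_{lm}\colon i_l\to i_m$. On hom objects, $\varphi$ consists of functors
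\[
\varphi_{lm}\colon\theta(l,m)\to G(i_m)(a_{lm*}x_l,x_m).
\]
Define $\bar\varphi\colon\theta\to G(i_k)$ by $\bar\varphi(l)=a_{lk*}x_l$ on objects and by $a_{mk*}\varphi_{lm}$ on hom objects. The composition law of $\Gr(G)$ shows that this is a functor.

A marked transformation $\varphi\to\iota(j,\psi)$ consists of morphisms $b_l\colon i_l\to j$ and marked morphisms $w_l\colon b_{l*}x_l\to\psi(l)$ such that
\[
b_ma_{lm}=b_l\qquad\text{and}\qquad w_m\circ b_{m*}\varphi_{lm}(f)=\psi(f)\circ w_l
\]
for all $l\le m$ and all cells $f$ of $\theta(l,m)$. The first condition says that $b_l=b\,a_{lk}$ for $b=b_k$. The second then says that $w$ is a marked transformation $b_*\bar\varphi\to\psi$. So we have a bijection
\[
\Hom\big(\varphi,\iota(j,\psi)\big)\cong\Hom_{E_\theta}\big((i_k,\bar\varphi),(j,\psi)\big),
\]
natural in $(j,\psi)$. Hence $\iota$ has a left adjoint.
\end{proof}

\begin{remark}
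The left adjoint uses the last object of $\theta$ and is not natural in $\theta$. This does no harm, because $\iota$ is natural and equivalences are checked at each level separately.
\end{remark}

\subsection{Strictifying $\Theta$-Spaces}

\begin{definition}
A \emph{cell system} is a small category $\bT$ with a fully faithful functor $\bT\to n\Cat\times\Cat$, written $t\mapsto(A_t,B_t)$, whose image contains $\Theta\times\Delta$. We put
\[
P(t)=N_\Theta A_t\times NB_t\in\sP(\Theta),\qquad T(t)=A_t^\flat\times B_t^\sharp\in\Rel_n .
\]
For a $\Theta$-space $X$, let $\bT_{/X}$ be the category of pairs $(t,\phi\colon P(t)\to X)$. Regarding $P$ and $T$ as functors on $\bT_{/X}$, we define
\[
\Gamma X=\Gr(T),\qquad HX=\Diag\int_\Theta P .
\]
\end{definition}

The basic example is $\bT=\Theta\times\Delta$, for which $\bT_{/X}$ is the category of elements of $X$. We use a second example in Corollary~\ref{cor:monoidal}.

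We have three natural maps.
\begin{itemize}
\item The map $\pi\colon HX\to X$. A $k$-simplex of $HX[\theta]$ is a string $(t_0,\phi_0)\to\dots\to(t_k,\phi_k)$ together with functors $a\colon\theta\to A_{t_0}$ and $b\colon[k]\to B_{t_0}$. The map $\pi$ sends it to $\phi_0(a,b)$.
\item The map $\eta\colon HX\to R\Gamma X$, given by $\kappa\colon P\to RT$ followed by the map of Theorem~\ref{the:comparison}. It sends the simplex above to the functor $\theta^\flat\times[k]^\sharp\to\Gamma X$ that takes $(x,l)$ to the image of $(a(x),b(l))$ in the fiber $T(t_l)$.
\item The map $\varepsilon\colon\Gamma RC\to C$. By Lemma~\ref{lem:basic}(4), the objects of $\bT_{/RC}$ are the relative functors $\phi\colon T(t)\to C$. We let $\varepsilon$ send $((t,\phi),x)$ to $\phi(x)$. On each summand of a hom object it is given by the functor $\phi$ belonging to the target.
\end{itemize}

\begin{theorem}\label{the:inverse}
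For every cell system, every $\Theta$-space $X$ and every relative $n$-category $C$, the maps
\[
X\xleftarrow{\ \pi\ }HX\xrightarrow{\ \eta\ }R\Gamma X\qquad\text{and}\qquad\Gamma RC\xrightarrow{\ \varepsilon\ }C
\]
are level-wise equivalences.
\end{theorem}

\begin{proof}
For $\eta$ this follows from Lemma~\ref{lem:basic}(3) and Theorem~\ref{the:comparison}.

For $\pi$, fix $\theta$ and $q$, and choose $t'\in\bT$ with image $(\theta,[q])$. Then $P(t)[\theta]_q=\Hom_\bT(t',t)$. Hence the simplicial set $k\mapsto(\int_\Theta P)[\theta,k]_q$ is the nerve of
\[
\coprod_{\xi\in X[\theta]_q}(\bT_{/X})_{(t',\xi)/}.
\]
Each summand has an initial object, so this nerve maps to the set $X[\theta]_q$ by a weak equivalence. The diagonal of a level-wise weak equivalence of bisimplicial sets is a weak equivalence. So $\pi$ is a weak equivalence at $\theta$.

Finally let $X=RC$. By the formulas above, $R\varepsilon\circ\eta$ sends a simplex to the functor $\phi_0\circ(a\times b)$. Thus $R\varepsilon\circ\eta=\pi$, and $R\varepsilon$ is a level-wise equivalence by $2$-out-of-$3$.
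\end{proof}

\begin{corollary}\label{cor:equiv}
For every set $S$, the functors $R$ and $\Gamma$ preserve $S$-equivalences. They induce inverse equivalences between the $\infty$-categories obtained from $\Rel_n$ and $\sP(\Theta)$ by inverting the $S$-equivalences.
\end{corollary}

\begin{proof}
The functor $R$ preserves $S$-equivalences by definition. The functor $\Gamma$ does so because $R\Gamma$ is naturally level-wise equivalent to the identity. Theorem~\ref{the:inverse} supplies the natural equivalences.
\end{proof}

\begin{lemma}\label{lem:gaunt}
For $\bT=\Theta\times\Delta$, the $n$-category $\Gamma X$ is gaunt.
\end{lemma}

\begin{proof}
All isomorphisms in $\Theta\times\Delta$, and hence in $\bT_{/X}$, are identities. So an invertible $1$-morphism of $\Gamma X$ lies in a fiber $\theta\times[q]$. An invertible higher cell lies in a hom object of such a fiber. These fibers are gaunt.
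\end{proof}

\section{The Level-Wise Model Structure}\label{sec:level}
To obtain a model structure we need a class of pushouts that $R$ turns into homotopy pushouts. General pushouts of strict $n$-categories are hard to compute. We will only need pushouts that create no new cells inside hom objects.

\subsection{Dwyer Inclusions}

\begin{definition}
An inclusion of posets $P\subset Q$ is a \emph{Dwyer inclusion} if $P$ is downward closed and there are an upward closed subset $U\supset P$ and a monotone retraction $r\colon U\to P$ with $r(u)\le u$.
\end{definition}

For $p\in P$ and $v\in Q$ we then have $p\le v$ if and only if $v\in U$ and $p\le r(v)$.

\begin{example}[\cite{Tho80}]\label{ex:dwyer}
Let $c$ be the left adjoint of $N$, and let $Z\subset\Delta[q]$ be a subcomplex. Then $c\Sd^2Z$ is the poset of nonempty chains of nondegenerate simplices of $Z$, and its nerve is $\Sd^2Z$. The inclusion $c\Sd^2Z\subset c\Sd^2\Delta[q]$ is a Dwyer inclusion. Indeed, take for $U$ the chains that meet $Z$, and let $r$ intersect a chain with $Z$.
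\end{example}

\begin{proposition}\label{prop:dwyer}
Let $P\subset Q$ be a Dwyer inclusion and $A$ a relative $n$-category. Then $R$ takes every pushout square
\[
\begin{tikzcd}
A\times P^\sharp\arrow[r,"f"]\arrow[d]&C\arrow[d]\\
A\times Q^\sharp\arrow[r]&D
\end{tikzcd}
\]
in $\Rel_n$ to a level-wise homotopy pushout square.
\end{proposition}

\begin{proof}
All posets in this proof are maximally marked. Put $V=Q\setminus P$.

\emph{Step 1: the pushout.} Define a relative $n$-category $D$ as follows. It contains $C$ and $A\times V$ as full subcategories, and has no other objects. There are no morphisms from $A\times V$ to $C$. The remaining hom objects are
\[
D\big(c,(a,v)\big)=\begin{cases}C\big(c,f(a,rv)\big)&v\in U,\\ \emptyset&v\notin U.\end{cases}
\]
On these $C$ acts by precomposition, and $A\times(U\cap V)$ acts by postcomposition through $f\circ(\id\times r)$. A morphism $c\to(a,v)$ is marked if the corresponding morphism of $C$ is marked.

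Define $g\colon A\times Q\to D$ to be $f$ on $A\times P$ and the identity on $A\times V$. For $p\le v$ with $p\in P$ and $v\in V$, we identify the hom object from $(a,p)$ to $(a',v)$ with the one from $(a,p)$ to $(a',rv)$ and apply $f$. For $v\in U\cap V$, let $e_{a,v}\colon(a,rv)\to(a,v)$ be the evident marked morphism of $A\times Q$. It is natural in $(a,v)$.

Suppose $h\colon C\to E$ and $h'\colon A\times Q\to E$ are relative functors that agree on $A\times P$. Every cell of $D(c,(a,v))$ has the form $g(e_{a,v})\circ m$ for a unique cell $m$ of $C(c,f(a,rv))$. A common extension of $h$ and $h'$ must send it to $h'(e_{a,v})\circ h(m)$. This assignment preserves markings, and it respects composition by naturality of $e$. It extends $h'$, because every cell from $(a',p)$ to $(a,v)$ in $A\times Q$ factors through $e_{a,v}$. So $D$ is the pushout.

\emph{Step 2: a strict pushout of $\Theta$-spaces.} Let $D_U\subset D$ be the full subcategory on the objects of $C$ and of $A\times(U\cap V)$. By Step 1 for $P\subset U$, it is the pushout of $A\times U$ and $C$ along $A\times P$. Every object of $D$ lies in $D_U$ or in $A\times V$, and no morphism leaves either of these full subcategories.

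Every object of $\theta\times[q]$ receives a morphism from $(0,0)$. So a functor $\theta\times[q]\to D$ factors through $D_U$ or through $A\times V$. This means that
\[
RD=RD_U\cup R(A\times V),\qquad RD_U\cap R(A\times V)=R\big(A\times(U\cap V)\big).
\]
The same holds with $A\times Q$ and $A\times U$ in place of $D$ and $D_U$. By pushout cancellation, the right-hand square in
\[
\begin{tikzcd}
R(A\times P)\arrow[r]\arrow[d]&R(A\times U)\arrow[r,hook]\arrow[d]&R(A\times Q)\arrow[d]\\
RC\arrow[r]&RD_U\arrow[r,hook]&RD
\end{tikzcd}
\]
is a pushout along a monomorphism. It is therefore a level-wise homotopy pushout.

\emph{Step 3: a deformation.} The inequality $r(u)\le u$ gives a marked deformation retraction $A\times U\times[1]^\sharp\to A\times U$ onto $A\times P$, which is constant on $A\times P$. Since $-\times[1]^\sharp$ preserves pushouts, it induces a marked deformation retraction of $D_U$ onto $C$. By Lemma~\ref{lem:basic}(2), both horizontal maps in the left-hand square are level-wise equivalences. Hence the outer rectangle is a level-wise homotopy pushout.
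\end{proof}

\subsection{The Model Structure}
Applying $\Ex^2$ at each level gives a functor $\Ex^2R\colon\Rel_n\to\sP(\Theta)$. It receives a natural level-wise equivalence from $R$. It has a left adjoint $K$, which satisfies
\[
K(F[\theta]\times Z)=\theta^\flat\times(c\Sd^2Z)^\sharp
\]
for every simplicial set $Z$.

\begin{theorem}\label{the:level}
There is a proper combinatorial model structure on $\Rel_n$ with the following specifications.
\begin{itemize}
\item[(W)] The weak equivalences are the level-wise equivalences.
\item[(F)] A map $f$ is a fibration if and only if $\Ex^2Rf$ is a level-wise Kan fibration.
\item[(C)] The cofibrations are generated by the maps
\begin{equation}\label{eq:gen}
\theta^\flat\times(c\Sd^2\partial\Delta[q])^\sharp\to\theta^\flat\times(c\Sd^2\Delta[q])^\sharp .
\end{equation}
\end{itemize}
The adjunction $(K,\Ex^2R)$ is a Quillen equivalence with the projective model structure on $\sP(\Theta)$.
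\end{theorem}

\begin{proof}
We transfer the projective model structure along the adjunction \cite[Theorem 11.3.2]{Hir03}. Since $\Rel_n$ is locally presentable, we only have to show that relative cell complexes built from the maps
\[
K\big(F[\theta]\times\Lambda[q]_i\big)\to K\big(F[\theta]\times\Delta[q]\big)
\]
are level-wise equivalences. By Lemma~\ref{lem:basic}(3), $R$ takes such a map to one that is level-wise equivalent to $F[\theta]\times\Sd^2\Lambda[q]_i\to F[\theta]\times\Sd^2\Delta[q]$. So it is a level-wise equivalence. By Example~\ref{ex:dwyer} and Proposition~\ref{prop:dwyer}, so are its pushouts. Transfinite compositions are covered by Lemma~\ref{lem:basic}(1).

The model structure is right proper, because $\Ex^2R$ preserves pullbacks and creates fibrations and weak equivalences. By Proposition~\ref{prop:dwyer}, weak equivalences are stable under pushout along any pushout of a map \eqref{eq:gen}. They are also stable under filtered colimits and retracts, which gives left properness.

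Finally, $\Ex^2R$ preserves all weak equivalences. It induces an equivalence of homotopy categories by Corollary~\ref{cor:equiv} for $S=\emptyset$. So the Quillen adjunction is a Quillen equivalence.
\end{proof}

\section{Localized Model Structures}\label{sec:local}
So far no Segal condition has appeared. We now localize, and then describe the resulting weak equivalences without reference to $R$.

\subsection{The $S$-Localized Model Structure}

\begin{theorem}\label{the:local}
Let $S$ be a set of maps of $\Theta$-spaces. There is a left proper combinatorial model structure on $\Rel_n$ with the following specifications.
\begin{itemize}
\item[(W)] The weak equivalences are the $S$-equivalences.
\item[(F)] An object $C$ is fibrant if and only if $\Ex^2RC$ is level-wise Kan and $S$-local.
\item[(C)] The cofibrations are generated by the maps \eqref{eq:gen}.
\end{itemize}
The adjunction $(K,\Ex^2R)$ is a Quillen equivalence with the $S$-localized projective model structure on $\sP(\Theta)$.
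\end{theorem}

\begin{proof}
We may assume that $S$ consists of maps between projectively cofibrant objects. The model structure of Theorem~\ref{the:level} is left proper and combinatorial, so its left Bousfield localization at $K(S)$ exists \cite[Theorem 4.7]{Bar10}. The Quillen equivalence descends to the localizations by \cite[Theorem 3.3.20]{Hir03}.

Before localizing, $R$ induces an equivalence of underlying $\infty$-categories that takes $K(S)$ to $S$. It therefore matches local objects and local equivalences on the two sides. This gives (W) and (F).
\end{proof}

\subsection{The Classification Diagram Computes the Localization}
In this subsection $S$ is admissible and $E$ is an $S$-local object. We work in the $\infty$-category of presheaves of spaces on $\Theta$, and $\Map$ denotes its mapping spaces.

\begin{definition}
For a relative $n$-category $B$, let $\Map^w(B,E)\subset\Map(N_\Theta B,E)$ be the union of the components of maps that send marked morphisms to equivalences. For a $\Theta$-space $X$, let $\Map^\natural(X\times F[1],E)\subset\Map(X\times F[1],E)$ be the union of the components of maps that send every edge $\{x\}\times F[1]$ to an equivalence.
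\end{definition}

\begin{lemma}\label{lem:cylinder}
The projection induces an equivalence $\Map(X,E)\to\Map^\natural(X\times F[1],E)$.
\end{lemma}

\begin{proof}
Every vertex of a colimit comes, up to a path, from one of its terms. So both sides take colimits in $X$ to limits, and we may assume $X=F[\theta]$ with $\theta=[k](c_1,\dots,c_k)$.

For $0\le i\le k$, let $P_i\subset\theta\times[1]$ be the full subcategory on
\[
(0,0),\dots,(i,0),(i,1),\dots,(k,1).
\]
Then $P_i\cong[k+1](c_1,\dots,c_i,[0],c_{i+1},\dots,c_k)$, and the projection identifies $Q_i=P_{i-1}\cap P_i$ with $\theta$. The objects in the image of a functor $\theta'\to\theta\times[1]$ form a chain in $[k]\times[1]$, so the functor factors through some $P_i$. Moreover $P_j\cap P_i\subset Q_i$ for $j<i$. Hence
\[
F[\theta]\times F[1]=F[P_0]\cup_{F[Q_1]}F[P_1]\cup_{F[Q_2]}\dots\cup_{F[Q_k]}F[P_k],
\]
an iterated pushout along monomorphisms.

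Let $E^\natural[P_i]\subset E[P_i]$ consist of the components on which the edge $(i,0)\to(i,1)$ is an equivalence. Then
\[
\Map^\natural(F[\theta]\times F[1],E)\simeq E^\natural[P_0]\times_{E[Q_1]}\dots\times_{E[Q_k]}E^\natural[P_k].
\]
The projections induce equivalences $E[\theta]\to E[Q_i]$. They also induce equivalences $E[\theta]\to E^\natural[P_i]$, by the Segal and completeness conditions. So the limit is $E[\theta]$.
\end{proof}

\begin{corollary}\label{cor:homotopy}
Relative functors $B\to B'$ related by a marked transformation induce homotopic maps $\Map^w(B',E)\to\Map^w(B,E)$.
\end{corollary}

\begin{proof}
The transformation induces a map $\Map^w(B',E)\to\Map^\natural(N_\Theta B\times F[1],E)$. The two maps in question are its composites with the restrictions to the two ends. Both restrictions are retractions of the equivalence in Lemma~\ref{lem:cylinder}, so they are homotopic.
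\end{proof}

\begin{theorem}\label{the:localization}
Let $S$ be admissible and $C$ a relative $n$-category with marked morphisms $W$. For every $S$-local $E$, restriction along $N_\Theta C\to RC$ gives an equivalence
\[
\Map(RC,E)\simeq\Map^w(C,E).
\]
In other words, $L_SRC$ is the localization of $L_SN_\Theta C$ at $W$.
\end{theorem}

\begin{proof}
Let $C_q=C^{[q]^\sharp}$. Then $RC[\theta]_q=N_\Theta C_q[\theta]$, so $RC$ is the geometric realization of $q\mapsto N_\Theta C_q$. This gives
\[
\Map(RC,E)\simeq\lim_{[q]\in\Delta}\Map(N_\Theta C_q,E).
\]

We first show that every map $RC\to E$ restricts to a point of $\Map^w(C_q,E)$. A marked morphism of $C_q$ is a relative functor $B\to C$ with $B=([1]\times[q])^\sharp$. By naturality, the corresponding edge $F[1]\to N_\Theta C_q\to RC$ factors through $RB$. This is level-wise contractible by Lemma~\ref{lem:basic}(3). So the edge is sent to a morphism of $E$ that is homotopic to an identity.

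The simplicial operators are relative functors, so the spaces $\Map^w(C_q,E)$ form a cosimplicial subspace. We conclude that
\[
\Map(RC,E)\simeq\lim_{[q]\in\Delta}\Map^w(C_q,E).
\]

Let $s\colon C\to C_q$ be the inclusion of constant strings and $e\colon C_q\to C$ evaluation at $0$. Then $es=\id$, and there is a marked transformation $se\to\id$. By Corollary~\ref{cor:homotopy}, $s$ induces an equivalence on $\Map^w(-,E)$. By $2$-out-of-$3$, so do all simplicial operators. As $\Delta$ is weakly contractible, the limit is $\Map^w(C_0,E)=\Map^w(C,E)$.
\end{proof}

\section{Relative $n$-Categories and $(\infty,n)$-Categories}\label{sec:infn}
We now take $S=S_n$, and then discuss variants and examples.

\subsection{The Model Structure for $(\infty,n)$-Categories}
For a relative $n$-category $(C,W)$, let $C[W^{-1}]$ be the universal $(\infty,n)$-category under $C$ in which the morphisms of $W$ are invertible.

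\begin{theorem}\label{the:main}
Let $1\le n\le\omega$. There is a left proper combinatorial model structure on $\Rel_n$, with cofibrations generated by the maps \eqref{eq:gen}, that has the following properties.
\begin{enumerate}
\item A relative functor $(C,W)\to(C',W')$ is a weak equivalence if and only if $C[W^{-1}]\to C'[W'^{-1}]$ is an equivalence.
\item It is Quillen equivalent to the $S_n$-localized projective model structure on $\sP(\Theta_n)$, and hence to Rezk's model structure. The induced equivalence from its underlying $\infty$-category to $\Cat_{(\infty,n)}$ is $(C,W)\mapsto C[W^{-1}]$.
\item Every $(\infty,n)$-category $X$ is the localization of the gaunt $n$-category $\Gamma X$, formed with $\bT=\Theta\times\Delta$, at its marked $1$-morphisms.
\item For $G\colon I\to\Rel_n$, the localization of $\Gr(G)$ is the colimit of the localizations of the $G(i)$.
\end{enumerate}
\end{theorem}

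\begin{proof}
Apply Theorem~\ref{the:local} with $S=S_n$. By Theorem~\ref{the:localization} we have $L_{S_n}RC\simeq C[W^{-1}]$, which gives (1) and (2). Rezk's model structure is the $S_n$-localized injective one, and the identity is a Quillen equivalence to it from the projective one. Part (3) follows from Theorem~\ref{the:inverse} and Lemma~\ref{lem:gaunt}. Part (4) follows from Theorem~\ref{the:comparison}, since $L_{S_n}$ preserves colimits.
\end{proof}

\begin{remark}
Other choices of $S$ give other theories. If $S$ consists only of the Segal maps, relative $n$-categories model Segal $\Theta_n$-spaces. If we add to $S_n$ the maps that invert all cells of dimension greater than $k$, they model $(\infty,k)$-categories.
\end{remark}

\subsection{Changing the Marking}
If all $1$-morphisms are to be inverted, the marking can be dropped.

\begin{corollary}\label{cor:unmarked}
Let $S$ contain $S_n$ and the map $F[1]\to F[0]$. There is a left proper combinatorial model structure on $n\Cat$ whose weak equivalences are the functors $f$ for which $N_\Theta f$ is an $S$-equivalence. It is Quillen equivalent to the $S$-localized projective model structure on $\sP(\Theta)$. In particular, strict $n$-categories model the $(\infty,n)$-categories in which all $1$-morphisms are invertible.
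\end{corollary}

\begin{proof}
Every $1$-morphism of an $S$-local object is invertible. So by Theorem~\ref{the:localization}, $N_\Theta C\to RC$ is an $S$-equivalence for every relative $n$-category $C$. Hence the forgetful functor $\Rel_n\to n\Cat$ preserves and reflects weak equivalences.

Take the underlying functors of the maps \eqref{eq:gen} as generating cofibrations. By \cite[Proposition A.2.6.13]{Lur09}, the model structure exists once we verify three conditions.
\begin{itemize}
\item \emph{The weak equivalences form a perfect class.} The $S$-equivalences of $\Theta$-spaces do, and $N_\Theta$ preserves filtered colimits.
\item \emph{They are stable under pushout along pushouts of generators.} Any functor from the underlying $n$-category of the source of \eqref{eq:gen} to $C$ is a relative functor to $C^\sharp$. The forgetful functor preserves pushouts, so Proposition~\ref{prop:dwyer} shows that $N_\Theta$ takes the pushout square to an $S$-local homotopy pushout.
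\item \emph{A functor $p$ with the right lifting property against the generators is a weak equivalence.} By adjunction, $p^\sharp$ is a trivial fibration in $\Rel_n$.
\end{itemize}
The forgetful functor is now left Quillen and creates weak equivalences, and the counit of its adjunction with $(-)^\sharp$ is the identity. So it is a Quillen equivalence, and we conclude by Theorem~\ref{the:local}.
\end{proof}

\begin{remark}
If $S$ inverts all cells, the weak equivalences are detected by the realization of the cellular nerve. For finite $n$ these are the Thomason equivalences \cite{AM20}. A model structure with these weak equivalences was constructed in \cite{Ope26}, with fibrations detected by the Street nerve. We make no claim about those fibrations.
\end{remark}

Next we move the marking up one dimension. A category enriched in $\Rel_{n-1}$ is a strict $n$-category with a set of marked $2$-morphisms that contains the identities and is closed under both compositions. Since $R$ preserves products, applying it to hom objects gives a category enriched in $\Theta_{n-1}$-spaces. This amounts to localizing each hom $(n-1)$-category.

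\begin{corollary}\label{cor:monoidal}
Let $n$ be finite.
\begin{enumerate}
\item The $\infty$-category obtained from monoids in $\Rel_n$ by inverting the underlying weak equivalences is equivalent to that of monoidal $(\infty,n)$-categories.
\item Let $n\ge2$. Consider categories enriched in $\Rel_{n-1}$, and invert the functors that become Dwyer--Kan equivalences after applying $R$ to hom objects. The resulting $\infty$-category is equivalent to $\Cat_{(\infty,n)}$.
\end{enumerate}
\end{corollary}

\begin{proof}
We work in dimension $n$ for (1) and in dimension $n-1$ for (2). Let $\bT$ be the cell system whose objects are finite words $((\theta_1,[q_1]),\dots,(\theta_r,[q_r]))$, with image $(\prod\theta_i,\prod[q_i])$. Concatenation makes $\bT$ strict monoidal, and $P$ and $T$ are strong monoidal for the Cartesian products.

The functors
\[
\bT_{/X}\times\bT_{/Y}\to\bT_{/X\times Y},\qquad\big((t,\phi),(t',\phi')\big)\mapsto(tt',\phi\times\phi'),
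\]
together with the empty word, make $\Gamma$ and $H$ lax monoidal. The formulas for $\pi$, $\eta$ and $\varepsilon$ commute with concatenation, so these transformations are monoidal. Hence Theorem~\ref{the:inverse} lifts to monoids and to enriched categories. In the second case it gives natural functors that are the identity on objects and level-wise equivalences on hom objects.

As in Corollary~\ref{cor:equiv}, we may therefore replace relative categories by $\Theta$-spaces in both statements. Rezk's model structure is Cartesian and all its objects are cofibrant \cite{Rez10}. So (1) follows from \cite[Theorem 4.1.8.4]{Lur17}, which identifies monoids in such a model category with associative algebras in its underlying $\infty$-category. Part (2) follows from the theorem of Bergner and Rezk that categories enriched in $\Theta_{n-1}$-spaces, up to Dwyer--Kan equivalence, model $(\infty,n)$-categories \cite{BR13,BR20}.
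\end{proof}

For $n=1$, part (1) is due to Arakawa \cite{Ara25}.

\subsection{Low-Dimensional Examples}
For $n=1$, Theorem~\ref{the:main} gives a model structure with the weak equivalences of \cite{BK12a}, but with a different choice of generating cofibrations. We subdivide only the marked direction and leave $\theta$ untouched. This is why the argument is insensitive to $n$.

\begin{example}
Let $M$ be a braided monoidal category. Its double delooping is an $(\infty,3)$-category whose $1$-morphisms are all invertible. By Corollary~\ref{cor:unmarked}, it is obtained from a strict $3$-category by inverting all $1$-morphisms. The braiding of $M$ need not be symmetric, although the endomorphisms of an identity $1$-morphism in a strict $3$-category commute strictly. So inverting $1$-morphisms does remove the Eckmann--Hilton obstruction.
\end{example}

Our last example shows that Corollary~\ref{cor:monoidal}(2) cannot be iterated.

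\begin{example}\label{ex:three}
Let $3\le n<\omega$ and let $C$ be a strict $n$-category with marked $3$-morphisms. By this we mean a category enriched in categories enriched in $\Rel_{n-2}$. Localization $\Rel_{n-2}\to\Cat_{(\infty,n-2)}$ preserves finite products, as $R$ and $L_{S_{n-2}}$ do. Localizing the two-fold hom objects of $C$ and completing therefore gives an $(\infty,n)$-category $X$. Completion does not change hom objects \cite{GH15}. We claim that $X$ is never the $\infty$-groupoid $S^2$.

Suppose that it is. Choose an object $x$ of $C$, and let $M$ be the endomorphism object of $\id_x$. It is a strictly commutative monoid, and its localization is the space $\Omega^2S^2$. Inverting morphisms does not change the realization, so $\Omega^2S^2$ is the realization of the cellular nerve of $M$. By \cite{AM20} this is equivalent to the Street nerve of $M$, which is a simplicial commutative monoid.

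The unit component of a simplicial commutative monoid is a product of Eilenberg--Mac Lane spaces. Precomposition with the Hopf map $S^3\to S^2$ would therefore vanish on $\pi_2(\Omega^2S^2)$. But this is the map $\pi_4(S^2)\to\pi_5(S^2)$, which is an isomorphism of groups of order two.
\end{example}

\section{What Is Still Open?}\label{sec:next}
We close with three questions that we have not answered.

\begin{enumerate}
\item \textbf{Fibrant Objects:} Theorem~\ref{the:local} describes fibrancy through $\Ex^2R$. Is there a usable criterion in terms of the strict $n$-category itself, such as a higher calculus of fractions?
\item \textbf{Symmetric Monoidal Structures:} Concatenation of words commutes only up to isomorphism, so the proof of Corollary~\ref{cor:monoidal} does not treat symmetric monoidal $(\infty,n)$-categories. Is each of them the localization of a permutative strict $n$-category?
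\item \textbf{Marked $2$-Morphisms:} Corollary~\ref{cor:monoidal}(2) is an equivalence of homotopy theories. Is it induced by a model structure on categories enriched in $\Rel_{n-1}$, as in \cite{Pav24} for categories enriched in the Thomason model structure?
\end{enumerate}

\end{document}
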